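\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\la}{\lambda}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Central polynomials of order one]
{The least degree of a central polynomial of order one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 16R10, Secondary 15A24, 16R30}

\begin{abstract}
A central polynomial for $n\times n$ matrices has order one if it
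takes a value of valuation one on the standard Iwahori order, as
Formanek's polynomial does. We prove that in characteristic zero the
least degree of a central polynomial of order one is exactly $4n-4$,
for every $n\ge 2$. We also show that a multilinear central
polynomial has degree at least $4n-10s$ if it is nonzero on some
substitution of matrix units of which $n+s$ are off the diagonal,
where $s\ge 1$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

\subsection{The earlier work}

Let $K$ be a field of characteristic zero and let $M_n=M_n(K)$,
$n\ge 2$. A noncommutative polynomial without constant term is
{\em central} for $M_n$ if its values on $M_n$ are scalar and not all
zero. Kaplansky asked whether central polynomials exist for every
$n$, and Formanek \cite{F1} and Razmyslov \cite{Ra} showed that they
do. Denote by $d(n)$ their least degree.

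Formanek's polynomial has degree $n^2$, and so does a later one of
Halpin \cite{Ha}. It is classical that $d(2)=4$, and Drensky and
Kasparian \cite{DK1, DK2} proved that $d(3)=8$. Drensky and
Piacentini Cattaneo \cite{DP} obtained $d(4)\le 13$, which Drensky
\cite{Dr} extended to $d(n)\le (n-1)^2+4$ for $n\ge3$. Formanek
\cite{F2} conjectured that $d(n)=(n^2+3n-2)/2$.

The elementary lower bound is $d(n)\ge 2n$. Stronger bounds are known
for special classes of polynomials. A theorem of Bergman shows that
Formanek's degree is optimal among polynomials
$c(x,y_1,\ldots,y_n)$ which are multilinear in the $y_i$. Drensky and
Kostadinov \cite{DKo} recently showed that $M_4$ has no central
polynomial of degree at most $12$ in two variables. Their paper also
contains an account of Bergman's theorem and of the history.

\subsection{The problem}

Formanek proved that his polynomial is nonzero by substituting
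$e_{12},e_{23},\ldots,e_{n1}$ for $n$ variables and a diagonal matrix
for the remaining one. We ask for the least degree of a central
polynomial which passes this test, with no restriction on its form or
on the number of its variables.

The test has an intrinsic formulation. Let
$$
\I_n=\{a\in M_n(K[t])\mid a(0) \text{ is upper triangular}\}
$$
be the standard Iwahori order. The values of a central polynomial $c$
on $\I_n$ are scalars divisible by $t$ (Lemma~\ref{lem:basic}). We
say that $c$ has {\em order one} if some value is not divisible by
$t^2$.

For a multilinear central polynomial $c$, define its {\em excess} to
be the least integer $s$ such that $c$ is nonzero on a substitution of
matrix units of which exactly $n+s$ are off the diagonal. Then
$s\ge0$, and $s=0$ if and only if $c$ has order one
(Lemma~\ref{lem:order}).

\subsection{The main results}

\begin{theorem}\label{th:main}
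Let $n\ge 2$.
\begin{enumerate}
\item The least degree of a central polynomial of order one for $M_n$
is exactly $4n-4$.
\item A multilinear central polynomial for $M_n$ of excess $s\ge1$
has degree at least $4n-10s$.
\end{enumerate}
\end{theorem}

The lower bounds are proved by a descent from $M_n$ to $M_{n-1}$
which lowers the degree by at least $4$. Every step of the descent
uses the equality $d(3)=8$, applied to an auxiliary polynomial on a
$3\times3$ corner. The polynomial which attains the bound in (1) is
explicit. It comes from a formula for the trace of a standard
polynomial with extra variables inserted symmetrically
(Theorem~\ref{th:formula}).

Since $(n^2+3n-2)/2-(4n-4)=(n-2)(n-3)/2$, part (1) has the following
consequence.

\begin{corollary}
We have $2n\le d(n)\le 4n-4$. In particular, Formanek's conjectural
value of $d(n)$ is too large for every $n\ge4$.
\end{corollary}

Theorem~\ref{th:main} falls short of determining $d(n)$ itself. The
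descent needs a substitution of small excess, and we do not know
whether a central polynomial of least degree always has one. The
following is true for $n=2,3$ and is not proved here for any $n\ge4$.

\begin{conjecture}\label{conj}
We have $d(n)=4n-4$ for all $n\ge2$.
\end{conjecture}

\subsection{The organization}

\begin{itemize}
\item In Section~\ref{sec:graphs}, we attach a graph to a substitution
of matrix units and compare the order with the excess.
\item In Section~\ref{sec:lower}, we carry out the descent and prove
the lower bounds.
\item In Section~\ref{sec:formula}, we establish the trace formula.
\item In Section~\ref{sec:sharp}, we use it to show that the bound
$4n-4$ is attained.
\end{itemize}

Notation: $e_{ij}$ are the matrix units, and
$s_k=\sum_{\sigma\in S_k}\sgn(\sigma)x_{\sigma(1)}\cdots
x_{\sigma(k)}$ is the standard polynomial. For
$S\subseteq\{1,\ldots,n\}$ we denote by $M_S$ the span of the $e_{ij}$
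with $i,j\in S$, and we identify $M_{n-1}$ with
$M_{\{1,\ldots,n-1\}}$.

\section{Central polynomials and their graphs}\label{sec:graphs}

\subsection{Scalar-valued polynomials}

Call a polynomial without constant term {\em scalar-valued} on $M_n$
if all its values are scalar, possibly all zero. Since $K$ has
characteristic zero, this property passes to multihomogeneous
components and to their linearizations, and it persists on
$M_n(K[t])$. The next lemma is well known.

\begin{lemma}\label{lem:basic}
A scalar-valued polynomial $c$ on $M_n$ vanishes on $M_{n-1}$ and on
the upper triangular matrices. If $c\ne0$, then $\deg c\ge 2n$.
\end{lemma}

\begin{proof}
A value on $M_{n-1}$ is a scalar matrix whose last diagonal entry is
zero, so it vanishes. In particular $c$ vanishes on $K$. A value on
upper triangular matrices therefore has zero diagonal, and it vanishes
as well. If $c\neq0$, linearization gives a nonzero multilinear
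identity of the upper triangular matrices of degree at most $\deg c$.
No such identity has degree less than $2n$, because an initial segment
of $e_{11},e_{12},e_{22},\ldots,e_{n-1,n},e_{nn}$ has a nonzero
product in only one order.
\end{proof}

\subsection{The graph of a substitution}

Let $c$ be multilinear and scalar-valued on $M_n$. A {\em unit
substitution} $\pi$ sends each variable to a matrix unit. Its
{\em graph} has vertices $1,\ldots,n$ and one arrow $i\to j$ for each
variable sent to $e_{ij}$ with $i\ne j$. We identify the arrow with
that variable. A variable sent to $e_{ii}$ is not counted as an
arrow, and we say that it {\em sits at} $i$.

Suppose that $\pi(c)\neq0$. Every diagonal entry of $\pi(c)$ is then
nonzero. So from each vertex there is a closed walk which uses every
arrow exactly once and passes through every vertex at which a variable
sits. Hence the graph is strongly connected, and each vertex has the
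same positive number of incoming and outgoing arrows. We call a vertex
{\em simple} if this number is $1$. The graph has $n+s$ arrows with
$s\ge0$, and we call $s$ the {\em excess} of $\pi$. It is zero if and
only if the graph is an $n$-cycle.

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item A multilinear central polynomial has order one if and only if it
has excess zero.
\item If there is a central polynomial of order one and degree $N$,
then there is a multilinear one of degree at most $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The elements $t^ke_{ij}$, with $k\ge0$ for $i\le j$ and $k\ge1$
for $i>j$, form a $K$-basis of $\I_n$. If $c$ has order one, it is
nonzero on a substitution of basis elements of total degree $1$ in
$t$. At most one arrow of the underlying unit substitution goes from a
larger vertex to a smaller one. A closed walk through all the vertices
with this property is $1\to2\to\cdots\to n\to1$, so the excess is
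zero. Conversely, given a substitution of excess zero with nonzero
value, renumber the vertices so that its graph is this cycle, and
replace $e_{n1}$ by $te_{n1}$.

(2) A scalar-valued polynomial is central of order one if and only if
it is not an identity of the algebra $\I_n/t^2M_n(K[t])$. If $c$ is
not an identity of this algebra, then neither is the complete
linearization of some multihomogeneous component of $c$.
\end{proof}

\section{The lower bounds}\label{sec:lower}

Throughout this section $c$ is a multilinear central polynomial for
$M_n$, and $\pi$ is a unit substitution with $\pi(c)\ne0$. We shall
use the following result of Drensky and Kasparian \cite{DK1} (see also
\cite[Section~1]{DKo}).

\begin{theorem}\label{th:DK}
Over a field of characteristic zero, every central polynomial for
$M_3$ has degree at least $8$.
\end{theorem}

\subsection{Contraction to a corner}

Let $S$ be a set of vertices such that exactly one arrow $a$ leaves
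$S$ and exactly one arrow $b$ enters $S$. Write
$$
\pi(a)=e_{ik},\qquad \pi(b)=e_{lj},\qquad i,j\in S,\quad k,l\notin S.
$$
Let $X_S$ be the set of variables which $\pi$ sends into $M_S$, and
let $z$ be a new variable.

\begin{lemma}\label{lem:contract}
There is a multilinear polynomial $c_S$ in the variables
$X_S\cup\{z\}$ with the following properties.
\begin{enumerate}
\item It is scalar-valued on $M_S$.
\item Give the variables in $X_S$ arbitrary values in $M_S$. Then the
scalar value of $c_S$ at $z=e_{ij}$ equals the scalar value of $c$,
where the variables of $c$ outside $X_S$ are evaluated by $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X'$ be the set of variables of $c$ outside $X_S\cup\{a,b\}$.
They are sent by $\pi$ into the corner complementary to $M_S$.
Consider the monomials of $c$ of the form $w'awbw''$, where $w$ is a
word in all the variables of $X'$ and in no others. In each of them
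replace $awb$ by $\pi(w)_{kl}\,z$, with $\pi(w)=1$ if $w$ is empty.
Discard all other monomials, and call the result $c_S$.

Give the variables in $X_S$ values in $M_S$ and evaluate those in $X'$
by $\pi$. For $i',j'\in S$, put $a=e_{i'k}$ and $b=e_{lj'}$. A
monomial contributes to the $S\times S$ block of the value of $c$ only
if it has the above form, because it can leave $S$ only through $a$
and return only through $b$. Since
$e_{i'k}\pi(w)e_{lj'}=\pi(w)_{kl}e_{i'j'}$, this block is the value of
$c_S$ at $z=e_{i'j'}$. That value is therefore scalar, and (1) follows
by linearity in $z$. The case $(i',j')=(i,j)$ gives (2).
\end{proof}

\subsection{Three consecutive simple vertices}

\begin{proposition}\label{prop:three}
Let $n\ge4$, and suppose that the graph of $\pi$ contains a path
$i_1\to i_2\to i_3$ through three distinct simple vertices. Then there
is a unit substitution $\pi'$ with the same arrows as $\pi$, such that
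$\pi'(c)\ne0$ and at least three variables sit at one of the vertices
$i_1,i_2$.
\end{proposition}

\begin{proof}
Put $S=\{i_1,i_2,i_3\}$. The graph is strongly connected and has a
vertex outside $S$. Hence exactly one arrow enters $S$, at $i_1$, and
exactly one leaves it, at $i_3$. So Lemma~\ref{lem:contract} applies.

Let $Y$ be the set of variables sitting at vertices of $S$. The
variables of $c_S$ are those in $Y$, the two arrows of the path, and
$z$. Send the last three to $e_{i_1i_2}$, $e_{i_2i_3}$, $e_{i_3i_1}$,
and send each $y\in Y$ to the diagonal matrix
$\diag(y_1,y_2,y_3)$ on $S$, with indeterminate entries. The value of
$c_S$ is then a nonzero polynomial $Q$, linear in each triple
$(y_1,y_2,y_3)$. By Lemma~\ref{lem:contract}(2), the coefficient of
$\prod_{y\in Y}y_{f(y)}$ in $Q$ is the value of $c$ at the unit
substitution obtained from $\pi$ by letting each $y\in Y$ sit at
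$i_{f(y)}$.

Choose a maximal subset $Z\subseteq Y$ such that $Q$ remains nonzero
when we set $y_1=y_2=y_3=1$ for all $y\in Z$. Call the resulting
polynomial $Q'$. Substituting $1$ in $c_S$ for the variables in $Z$
gives a central polynomial for $M_S\cong M_3$ of degree
$3+|Y\setminus Z|$. By Theorem~\ref{th:DK},
$$
|Y\setminus Z|\ge5 .
$$
By the maximality of $Z$ and linearity, $Q'$ does not change when a
multiple of $(1,1,1)$ is added to any of its triples. So $Q'$ remains
nonzero when we set $y_3=0$ for all $y\in Y\setminus Z$. It follows
that $Q'$ has a nonzero coefficient for which every variable of
$Y\setminus Z$ sits at $i_1$ or at $i_2$. At least three of these
variables sit at the same vertex.

This coefficient of $Q'$ is a sum of coefficients of $Q$, all with the
same placement of $Y\setminus Z$. One of them is nonzero, and it
defines $\pi'$.
\end{proof}

\subsection{The descent}

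\begin{corollary}\label{cor:descent}
Under the assumptions of Proposition~\ref{prop:three}, there is a
multilinear central polynomial for $M_{n-1}$ of degree at most
$\deg c-4$ which is nonzero on a unit substitution of the same excess
as $\pi$.
\end{corollary}

\begin{proof}
Let $v\in\{i_1,i_2\}$ be a vertex at which at least three variables
sit under $\pi'$. Apply Lemma~\ref{lem:contract} to $\pi'$ and the set
$S$ of all vertices other than $v$. In passing from $c$ to $c_S$ we
lose the two arrows at $v$ and the variables sitting at $v$, and we
gain $z$. Thus $\deg c_S\le\deg c-4$.

By Lemma~\ref{lem:contract}(2), $c_S$ is nonzero on the induced unit
substitution. The predecessor and the successor of $v$ are distinct,
so $z$ is an arrow of this substitution. Its graph has one vertex and
one arrow fewer than the graph of $\pi$, and so it has the same
excess.
\end{proof}

\begin{theorem}\label{th:lower}
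Let $s$ be the excess of $\pi$. Then $\deg c\ge4n-4$ if $s=0$, and
$\deg c\ge 4n-10s$ if $s\ge1$.
\end{theorem}

\begin{proof}
We fix $s$ and use induction on $n$.

Let $s=0$. The cases $n=2$ and $n=3$ follow from
Lemma~\ref{lem:basic} and Theorem~\ref{th:DK}. For $n\ge4$ the graph
is an $n$-cycle. Corollary~\ref{cor:descent} and the induction
hypothesis give $\deg c-4\ge4(n-1)-4$.

Let $s\ge1$. If $n\le5s$, then $\deg c\ge2n\ge4n-10s$ by
Lemma~\ref{lem:basic}. Suppose that $n>5s$. The number $p$ of
non-simple vertices satisfies $1\le p\le s$, and exactly $p+s\le2s$
arrows leave these vertices. Starting with such an arrow, follow the
graph until a non-simple vertex is reached. By strong connectivity,
every simple vertex lies on one of the paths obtained in this way. If
each path had at most two simple vertices, we would have
$n\le s+4s$. So there are three consecutive simple vertices.
Corollary~\ref{cor:descent} and the induction hypothesis give
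$\deg c-4\ge4(n-1)-10s$.
\end{proof}

\section{A trace formula for the standard polynomial}
\label{sec:formula}

In this section we work over $\C$ and set $m=2n-1$.

\subsection{The functions $A_r$}

Let $r\ge0$. Denote by $\mathcal W_r$ the set of words which begin
with $x_1$ and contain each of $x_1,\ldots,x_m,z_1,\ldots,z_r$ exactly
once. For $w\in\mathcal W_r$, let $\epsilon(w)$ be the sign of the
order in which the $x_k$ occur in $w$. Define a function of $n\times
n$ matrices by
$$
A_r(x;z_1,\ldots,z_r)=\sum_{w\in\mathcal W_r}\epsilon(w)\tr(w).
$$
It is symmetric in the $z_i$. It is alternating in the $x_k$, because
a cyclic rotation of an odd number of letters is an even permutation.
We write
$$
\tau(x)=A_0(x)=\tr\bigl(x_1s_{2n-2}(x_2,\ldots,x_m)\bigr).
$$
The Amitsur--Levitzki theorem \cite{AL} states that $s_{2n-2}$
vanishes on $M_{n-1}$. Hence so does $\tau$.

The next lemma belongs to Kostant's approach \cite{Ko} to that
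theorem. We derive it from the skew Cauchy formula (see \cite{Ho}).

\begin{lemma}\label{lem:unique}
The alternating $m$-linear forms on $M_n$ which are invariant under
conjugation and vanish on $M_{n-1}$ form a space of dimension at most
one.
\end{lemma}

\begin{proof}
Write $M_n=V\otimes V^*$. The space of alternating $m$-linear forms is
$$
\Lambda^m(V^*\otimes V)=\bigoplus_{|\la|=m}S_\la V^*\otimes S_{\la'}V,
$$
where $\la'$ is the transpose of $\la$. The decomposition is natural
in each of the two factors. A summand contains a nonzero invariant
exactly when $\la=\la'$ and $\la$ has at most $n$ rows, and its
invariants are then the multiples of the canonical tensor. Restriction
to $M_{n-1}$ sends this tensor to the corresponding canonical tensor
for $\C^{n-1}$, which is nonzero if $\la$ has at most $n-1$ rows. The
only self-conjugate partition of $2n-1$ with $n$ rows is
$(n,1^{n-1})$.
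\end{proof}

\subsection{A Jacobian}

Let $\xi$ be a column and $\eta$ a row of $n$ indeterminates. For a
matrix $a$ put $\widehat a=\eta a\xi\in\C[\xi,\eta]$. Define a linear
functional on $\C[\xi,\eta]$ by
$$
\langle P\rangle=\Bigl(\exp\Bigl(\sum_i
\partial_{\xi_i}\partial_{\eta_i}\Bigr)P\Bigr)(0,0),
\qquad\text{so that}\qquad
\langle\xi^\alpha\eta^\beta\rangle=\delta_{\alpha\beta}\,\alpha!,
$$
where $\alpha!=\prod_i\alpha_i!$. Put
$$
E=\sum_i(\xi_i\partial_{\xi_i}-\eta_i\partial_{\eta_i}),\qquad
\omega=d\xi_1\wedge\cdots\wedge d\xi_n\wedge
d\eta_1\wedge\cdots\wedge d\eta_n .
$$
The functional $\langle\cdot\rangle$, the vector field $E$ and the
form $\omega$ are invariant under $(\xi,\eta)\mapsto(g\xi,\eta
g^{-1})$ for $g\in GL_n$.

We have $E\widehat a=0$ for every matrix $a$. In dimension $m+1$, an
$m$-form which is killed by contraction with $E$ is a multiple of
$\iota_E\omega$. So there is a rational function $J(x)$ of $\xi,\eta$
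such that
\begin{equation}\label{eq:J}
d\widehat x_1\wedge\cdots\wedge d\widehat x_m=J(x)\,\iota_E\omega .
\end{equation}
It is multilinear and alternating in $x_1,\ldots,x_m$.

\begin{lemma}\label{lem:tree}
Let $x_k=e_{i_kj_k}$ for $1\le k\le m$. Consider the bipartite graph
on the $2n$ vertices $\eta_i,\xi_j$ with edges
$\{\eta_{i_k},\xi_{j_k}\}$. If it is a tree, then
$$
J(x)=\pm\frac{\prod_{k=1}^m\eta_{i_k}\xi_{j_k}}
{\prod_{i=1}^n\xi_i\eta_i},
$$
and otherwise $J(x)=0$. Consequently $J(x)\in\C[\xi,\eta]$ for all
matrices $x_k$, and $J$ vanishes on $M_{n-1}$.
\end{lemma}

\begin{proof}
Let $L$ be the lattice of integral combinations of the forms
$d\xi_j/\xi_j$ and $d\eta_i/\eta_i$ which are killed by $E$. It has
rank $m$, and $\Lambda^mL$ is generated by
$\iota_E\omega/\prod_i\xi_i\eta_i$. We have
$$
d\widehat x_k=\eta_{i_k}\xi_{j_k}\theta_k,\qquad
\theta_k=\frac{d\eta_{i_k}}{\eta_{i_k}}+\frac{d\xi_{j_k}}{\xi_{j_k}}
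\in L .
$$
If the graph is a tree, removing its leaves one at a time shows that
the $\theta_k$ form a basis of $L$. This gives the formula. Otherwise
the graph, which has $2n-1$ edges, contains a cycle. The cycle has
even length, and the alternating sum of the $\theta_k$ along it is
zero.

Every vertex of a tree on these $2n$ vertices lies on an edge. This
gives the last two assertions for matrix units, and the general case
follows by multilinearity.
\end{proof}

\begin{proposition}\label{prop:r0}
There is a sign $\kappa=\pm1$, depending only on $n$, such that
$\tau(x)=\kappa\langle J(x)\rangle$.
\end{proposition}

\begin{proof}
By \eqref{eq:J} we have $J(g^{-1}xg)(\xi,\eta)=J(x)(g\xi,\eta
g^{-1})$. Hence $\langle J(x)\rangle$ is invariant under conjugation.
It vanishes on $M_{n-1}$ by Lemma~\ref{lem:tree}. By
Lemma~\ref{lem:unique} it now suffices to compare the two forms at
$$
x=(e_{11},e_{12},e_{22},e_{23},\ldots,e_{n-1,n-1},e_{n-1,n},e_{n1}).
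$$
Only one ordering which begins with $e_{11}$ has nonzero trace, so
$\tau(x)=1$. The bipartite graph is the path
$\eta_n,\xi_1,\eta_1,\xi_2,\ldots,\eta_{n-1},\xi_n$. Thus
$J(x)=\pm\prod_{i<n}\xi_i\eta_i$ and $\langle J(x)\rangle=\pm1$.
\end{proof}

\subsection{The formula}

\begin{theorem}\label{th:formula}
For every $r\ge0$ and all $n\times n$ matrices $x_k$ and $z_i$,
$$
A_r(x;z_1,\ldots,z_r)=\kappa\,\langle J(x)\,\widehat z_1\cdots
\widehat z_r\rangle .
$$
\end{theorem}

\begin{proof}
Both sides are symmetric and multilinear in the $z_i$, so we may take
$z_1=\cdots=z_r=z$. Both are polynomial and invariant under
conjugation, so we may take $z=\diag(\zeta_1,\ldots,\zeta_n)$. By
multilinearity we may then take $x_k=e_{i_kj_k}$.

Let $d_j$ be the number of $k$ with $j_k=j$. Put $g=(1-qz)^{-1}$,
where $q$ is a formal variable. Then
\begin{equation}\label{eq:left}
\sum_{r\ge0}\frac{q^r}{r!}A_r(x;z,\ldots,z)=\tau(x_1g,\ldots,x_mg)
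=\tau(x)\prod_j(1-q\zeta_j)^{-d_j}.
\end{equation}
We claim that also
\begin{equation}\label{eq:right}
\sum_{r\ge0}\frac{q^r}{r!}\langle J(x)\widehat z^{\,r}\rangle
=\langle J(x)\rangle\prod_j(1-q\zeta_j)^{-d_j}.
\end{equation}
This is clear if $J(x)=0$. Otherwise Lemma~\ref{lem:tree} gives
$J(x)=\pm\xi^\alpha\eta^\beta$ with $\alpha_j=d_j-1$. Since $\widehat
z=\sum_j\zeta_j\xi_j\eta_j$, both sides of \eqref{eq:right} vanish if
$\alpha\ne\beta$. If $\alpha=\beta$, the left-hand side is
$$
\pm\prod_j\sum_{k\ge0}\frac{(\alpha_j+k)!}{k!}(q\zeta_j)^k
=\pm\,\alpha!\prod_j(1-q\zeta_j)^{-\alpha_j-1},
$$
as claimed. The theorem follows from \eqref{eq:left},
\eqref{eq:right} and Proposition~\ref{prop:r0}.
\end{proof}

\begin{remark}
On matrix units, Theorem~\ref{th:formula} expresses a signed count of
Eulerian circuits through a tree condition and a product of
factorials. It is thus a signed analogue of the BEST theorem
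\cite{AB}. Related formulas for the differential form
$\tr(A^{-1}dA)^{2n-1}$ were obtained by Brown and Schnetz \cite{BS}.
\end{remark}

\section{The sharpness of the bound}\label{sec:sharp}

\subsection{A polynomial of degree $4n-1$}

We combine Theorem~\ref{th:formula} with two devices which go back to
Razmyslov (cf.~\cite{Ra, F2}). The first is that a determinant can
absorb a trace. The second is that a trace which is linear in a
variable $y$ can be cut open at $y$.

Introduce variables $u_1,\ldots,u_n,v_1,\ldots,v_n$, and put
$$
G(x;u;v)=\sum_{\sigma\in S_n}\sgn(\sigma)\,
A_n(x;v_1u_{\sigma(1)},\ldots,v_nu_{\sigma(n)}).
$$
For $w\in\mathcal W_n$ and $1\le i\le n$, write $w=w_i'z_iw_i''$.
Define a multilinear polynomial of degree $4n-1$ with integer
coefficients by
$$
C_n=\sum_{\sigma\in S_n}\sum_{w\in\mathcal W_n}\sum_{i=1}^n
\sgn(\sigma)\,\epsilon(w)\;u_{\sigma(i)}\,w_i''\,w_i'\,v_i ,
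$$
where each $z_j$ in $w_i'$ and $w_i''$ is replaced by
$v_ju_{\sigma(j)}$.

\begin{proposition}\label{prop:scalar}
On $n\times n$ matrices over any commutative ring we have
$C_n=G\cdot 1$.
\end{proposition}

\begin{proof}
The assertion is an identity of polynomials with integer coefficients
in the matrix entries, so we may work over $\C$. Let $D(u)$ be the
determinant with columns $u_1\xi,\ldots,u_n\xi$, and let $D'(v)$ be
the determinant with rows $\eta v_1,\ldots,\eta v_n$. By
Theorem~\ref{th:formula},
\begin{equation}\label{eq:G}
G(x;u;v)=\kappa\bigl\langle J(x)\det(\eta v_iu_j\xi)_{i,j}\bigr\rangle
=\kappa\,\langle J(x)\,D'(v)\,D(u)\rangle .
\end{equation}
For every matrix $y$ we have
$\sum_jD(u_1,\ldots,yu_j,\ldots,u_n)=\tr(y)D(u)$. Also
$$
\tr(yu_{\sigma(i)}w_i''w_i'v_i)=\tr(w_i'v_iyu_{\sigma(i)}w_i'').
$$
Together with \eqref{eq:G}, these identities give
$$
\tr(yC_n)=\sum_{j=1}^nG(x;u_1,\ldots,yu_j,\ldots,u_n;v)
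=\tr(y)\,G(x;u;v).
$$
As $y$ is arbitrary, $C_n=G\cdot1$.
\end{proof}

\subsection{A polynomial of degree $4n-4$}

Let $c_n$ be obtained from $C_n$ by setting $x_1=u_1=v_1=1$. It is
multilinear in the remaining $4n-4$ variables.

\begin{theorem}\label{th:upper}
The polynomial $c_n$ is central for $M_n$ and has order one.
\end{theorem}

\begin{proof}
It is scalar-valued by Proposition~\ref{prop:scalar}. Consider the
unit substitution
\begin{gather*}
(x_2,\ldots,x_m)=(e_{12},e_{22},e_{23},e_{33},\ldots,e_{n-1,n},e_{nn}),
\\
v_j=e_{jj}\ \ (2\le j\le n),\qquad u_j=e_{jj}\ \ (2\le j<n),\qquad
u_n=e_{n1}.
\end{gather*}
Its graph is the cycle $1\to2\to\cdots\to n\to1$. The value of $c_n$
is an integer scalar, which we compute from \eqref{eq:G}.

Since $J$ is alternating, we may replace $x_1=\sum_ie_{ii}$ by
$e_{11}$. The bipartite graph is then the path
$\xi_1,\eta_1,\xi_2,\eta_2,\ldots,\xi_n,\eta_n$. By
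Lemma~\ref{lem:tree},
$$
J(x)=\pm\,\eta_1\cdots\eta_{n-1}\,\xi_2\cdots\xi_n .
$$
The two determinants are triangular, and
$$
D'(v)=\eta_1\cdots\eta_n,\qquad D(u)=\xi_1^2\,\xi_2\cdots\xi_{n-1}.
$$
The product of the three factors is
$\pm\,\xi_n\eta_n\prod_{i<n}(\xi_i\eta_i)^2$. So the value of $c_n$ is
$\pm2^{n-1}\ne0$. Thus $c_n$ is central of excess zero, and it has
order one by Lemma~\ref{lem:order}.
\end{proof}

\begin{remark}
For $n=2$ we have
$A_2(1,x_2,x_3;z_1,z_2)=2\tr\bigl([x_2,x_3](z_1z_2+z_2z_1)\bigr)$.
This gives
$$
c_2=2\bigl([x_2,x_3][v_2,u_2]+[v_2,u_2][x_2,x_3]\bigr),
$$
a multiple of the classical central polynomial for $2\times2$
matrices.
\end{remark}

\subsection{Proof of Theorem~\ref{th:main}}

By Lemma~\ref{lem:order} and Theorem~\ref{th:lower}, every central
polynomial of order one has degree at least $4n-4$. By
Theorem~\ref{th:upper} this degree is attained, which proves (1).
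Part (2) is the second assertion of Theorem~\ref{th:lower}. \qed

\begin{remark}
By Theorem~\ref{th:main}(1), Conjecture~\ref{conj} holds for a given
$n$ if and only if some central polynomial of least degree for $M_n$
has order one.
\end{remark}

\begin{thebibliography}{DKo}

\bibitem[AB]{AB} T.~van Aardenne-Ehrenfest and N.~G.~de Bruijn,
{\em Circuits and trees in oriented linear graphs}, Simon Stevin
{\bf 28} (1951), 203--217.

\bibitem[AL]{AL} S.~A.~Amitsur and J.~Levitzki, {\em Minimal
identities for algebras}, Proc. Amer. Math. Soc. {\bf 1} (1950),
449--463.

\bibitem[BS]{BS} F.~Brown and O.~Schnetz, {\em The wheel classes in
the locally finite homology of $\mathrm{GL}_n(\Z)$, canonical
integrals and zeta values}, arXiv:2402.06757.

\bibitem[Dr]{Dr} V.~Drensky, {\em New central polynomials for the
matrix algebra}, Israel J. Math. {\bf 92} (1995), 235--248.

\bibitem[DK1]{DK1} V.~Drensky and A.~Kasparian, {\em Polynomial
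identities of eighth degree for $3\times3$ matrices}, Annuaire Univ.
Sofia {\bf 77} (1983), 175--195.

\bibitem[DK2]{DK2} V.~Drensky and A.~Kasparian, {\em A new central
polynomial for $3\times3$ matrices}, Comm. Algebra {\bf 13} (1985),
745--752.

\bibitem[DKo]{DKo} V.~Drensky and B.~Kostadinov, {\em Central
polynomials of minimal degree for matrices}, arXiv:2601.07750.

\bibitem[DP]{DP} V.~Drensky and G.~M.~Piacentini Cattaneo, {\em A
central polynomial of low degree for $4\times4$ matrices}, J. Algebra
{\bf 168} (1994), 469--478.

\bibitem[F1]{F1} E.~Formanek, {\em Central polynomials for matrix
rings}, J. Algebra {\bf 23} (1972), 129--132.

\bibitem[F2]{F2} E.~Formanek, {\em The polynomial identities and
invariants of $n\times n$ matrices}, CBMS Regional Conference Series
in Mathematics {\bf 78}, Amer. Math. Soc., 1991.

\bibitem[Ha]{Ha} P.~Halpin, {\em Central and weak identities for
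matrices}, Comm. Algebra {\bf 11} (1983), 2237--2248.

\bibitem[Ho]{Ho} R.~Howe, {\em Perspectives on invariant theory: Schur
duality, multiplicity-free actions and beyond}, The Schur lectures
(1992), Israel Math. Conf. Proc. {\bf 8} (1995), 1--182.

\bibitem[Ko]{Ko} B.~Kostant, {\em A theorem of Frobenius, a theorem of
Amitsur--Levitski and cohomology theory}, J. Math. Mech. {\bf 7}
(1958), 237--264.

\bibitem[Ra]{Ra} Yu.~P.~Razmyslov, {\em On a problem of Kaplansky},
Izv. Akad. Nauk SSSR Ser. Mat. {\bf 37} (1973), 483--501.

\end{thebibliography}

\end{document}
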